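# Nonorientable surfaces with knot group of order two are classified by a lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to topological isotopy, the nonorientable surfaces with knot group $\mathbb Z_2$ in any simply connected 4-manifold that is closed or has boundary $S^3$. There is no restriction on the genus, the normal Euler number or the boundary knot. In $S^4$ the isotopy classes correspond bijectively to the odd unimodular lattices. In particular, every such surface in $S^4$ that is smooth, or has genus at most 8, is topologically unknotted.

## 1. Introduction

Manifolds are compact and topological, and 4-manifolds are oriented. Embedded surfaces are connected, proper and locally flat. A *$\mathbb Z_2$-surface* in a simply connected 4-manifold $N$ is a nonorientable surface $F$ with $\pi_1(N\setminus F)\cong\mathbb Z_2$. Its genus is $h=\dim H_1(F;\mathbb Z_2)$. Its normal Euler number, taken relative to the Seifert framing if there is a boundary, is $e$. In $S^4$ one has $|e|\le 2h$, and $F$ is *unknotted* if it is isotopic to a connected sum of standard projective planes.

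### Previous results

- Conway, Orson and Powell [COP], extending work of Lawson [Law] and Kreck [Kre], proved that a $\mathbb Z_2$-surface in $S^4$ is unknotted if $|e|<2h$ or $h\le3$.
- In $D^4$, they proved that $(h,e)$ determines a $\mathbb Z_2$-surface with boundary $K$, provided $|\det K|=1$ and either $|e-2\sigma(K)|<2h$ or $h\le 3$. For other knots they proved uniqueness after adding a tube.
- Pencovitch [Pen] added the cases $h=4,5$. He also showed that the obstruction set used in [COP] is nontrivial for $h=6,7$.
- Conway and Galvin [CG] constructed knotted, non-smoothable $\mathbb Z_2$-surfaces in $S^4$ for every $h\ge9$. Their double branched covers realise the forms $E\oplus\langle1\rangle^k$ with $E$ even, definite and unimodular.

As noted in [CG], this left the unknotting question open for $h=6,7,8$. To my knowledge it was also open whether smooth $\mathbb Z_2$-surfaces with $|e|=2h\ge 12$ are topologically unknotted, which forms occur, and whether the form determines the surface. We answer all of these questions, and treat arbitrary boundary knots and ambient manifolds as well.

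### New results

Let $N$ be a simply connected 4-manifold. Assume either that $N$ is closed, or that $\partial N=S^3$ and a knot $K\subset S^3$ is fixed. Let $\Sigma_K$ be the double branched cover of $K$, and put $T=H^2(\Sigma_K)\cong H_1(\Sigma_K)$. Let $\ell$ be the linking form on $T$, with its sign chosen so that it is the discriminant form of every simply connected filling of $\Sigma_K$. In the closed case put $K=\emptyset$, $T=0$ and $\sigma(K)=0$. Define the $\mathbb Q/\mathbb Z$-valued bilinear form
$$\mathcal D=\big(H_2(N;\mathbb Z_2),\ \tfrac12\,x\cdot y\big)\oplus(T,\ell).$$

A *lattice* is a finitely generated free abelian group with a nondegenerate integral symmetric bilinear form. It is *odd* if some $x\cdot x$ is odd. A *marked lattice* is a lattice $L$ together with an isometry $\iota\colon L^*/L\to\mathcal D$. An isomorphism of marked lattices is an isometry that respects the markings.

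Let $F\subset N$ be a $\mathbb Z_2$-surface with boundary $K$. Let $\Sigma$ be the double cover of $N$ branched along $F$, with involution $\tau$. We show in Section 3 that
$$L_F=\{x\in H_2(\Sigma):\tau x=-x\}$$
is naturally an odd marked lattice, and that
$$\operatorname{rk}L_F=h+b_2(N),\qquad \sigma(L_F)=\sigma(N)+\sigma(K)-e/2. \tag{1}$$
For $N=S^4$ or $D^4$, it is the whole intersection form of $\Sigma$.

**Theorem A.** *The assignment $F\mapsto L_F$ is a bijection from the $\mathbb Z_2$-surfaces in $N$ with boundary $K$, up to ambient isotopy rel boundary, to the isomorphism classes of odd marked lattices.*

Put $\bar L=L/(L\cap2L^*)$. Section 3 also gives a natural isomorphism $\psi\colon H_1(F;\mathbb Z_2)\to\bar L_F$.

**Theorem B.** *Let $F,F'\subset N$ be $\mathbb Z_2$-surfaces with boundary $K$, and let $\varphi\colon F\to F'$ be a homeomorphism that is the identity on $K$. Then $\varphi$ is induced by an ambient isotopy rel boundary if and only if $\psi'\varphi_*\psi^{-1}$ lifts to an isomorphism of marked lattices $L_F\to L_{F'}$.*

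**Corollary C.** *Isotopy classes of $\mathbb Z_2$-surfaces in $S^4$ correspond bijectively to isometry classes of odd unimodular lattices. A surface is unknotted if and only if its lattice is diagonalisable. In particular:*

1. *Every smooth $\mathbb Z_2$-surface in $S^4$ is topologically unknotted.*
2. *Every $\mathbb Z_2$-surface in $S^4$ with $h\le8$ is unknotted.*
3. *For $h=9,\dots,16$, and for each of $e=2h$ and $e=-2h$, there are exactly $2,2,2,3,3,4,5,6$ isotopy classes respectively.*

The next corollary removes the hypothesis $|\det K|=1$ from [COP]. Let $\mu$ be the minimal number of generators of $T$.

**Corollary D.** *Suppose $h\ge3$, $\ h+b_2(N)\ge\mu+2$, and $|\sigma(N)+\sigma(K)-e/2|<h+b_2(N)$. Then any two $\mathbb Z_2$-surfaces in $N$ with boundary $K$ and invariants $(h,e)$ are isotopic rel boundary.*

**Corollary E.** *The least genus of a $\mathbb Z_2$-surface in $D^4$ bounded by $K$ is the least rank of an odd lattice with discriminant form $(T,\ell)$. Every knot of determinant one bounds a locally flat Möbius band in $D^4$. Every knot with $T$ cyclic, for example every torus knot and every two-bridge knot, bounds a locally flat punctured Klein bottle.*

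By contrast, Batson [Bat] proved that the torus knot $T_{2n,2n-1}$ has smooth nonorientable 4-genus $n-1$. Feller and Golla [FG] had shown that its locally flat genus is smaller for $n\ge5$.

### Method

Uniqueness follows the scheme of Wall [Wal] and Boyer [Boy]. We glue two exteriors, find a Lagrangian complementary to both, and fill it in to get an $h$-cobordism. The algebra is manageable because cutting $F$ into a disc makes the relevant modules free. Existence uses stable realisation followed by surgery, as in [LW] and [CG].

It is essential to choose $\varphi$ to match the lattice isometry. The analogous freedom for knot group $\mathbb Z$ is used in [CPP]. For example, take the unknotted surface in $S^4$ with $|e|=2h$. By Theorem B, a self-homeomorphism is induced by an isotopy exactly when it permutes the $h$ crosscap classes. Let $w$ be the sum of these classes. For $h=6$, the map $x\mapsto x+(x\cdot w)w$ preserves the Guillou–Marin form but is not a permutation. So preserving that form, which is the only condition imposed on $\varphi$ in [COP], is not enough.

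## 2. Tools

### Algebra

Let $\Lambda=\mathbb Z[\tau]/(\tau^2-1)$, and let $\mathbb Z_\pm$ be $\mathbb Z$ with $\tau=\pm1$. Let $P$ be a $\Lambda$-module that is finitely generated and free over $\mathbb Z$, and write $P^\pm=\ker(1\mp\tau)$. By [Rei], $P$ is a direct sum of copies of $\mathbb Z_+$, $\mathbb Z_-$ and $\Lambda$. The Tate groups $P^\pm/(1\pm\tau)P$ count the summands $\mathbb Z_\pm$.

**(A)** *If $P$ is $\Lambda$-free and $r_1,\dots,r_k$ is a basis of a primitive subgroup of $P^+$, then $P$ has a $\Lambda$-basis $e_1,\dots,e_n$ with $(1+\tau)e_j=r_j$ for $j\le k$.*

Indeed, extend the $r_j$ to a basis of $P^+=(1+\tau)P$ and use $GL_n(\mathbb Z)\subset GL_n(\Lambda)$.

A $\tau$-invariant symmetric form on $P$ gives a symmetric $\Lambda$-bilinear form $\lambda(x,y)=x\cdot y+(x\cdot\tau y)\tau$. The first form is unimodular exactly when $\lambda$ is nonsingular.

### Topology

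From [FQ] we use normal bundles, transversality, generic immersions, the annulus theorem, and the additivity and bordism invariance of the Kirby–Siebenmann invariant $\operatorname{ks}$. We also use the following results.

**(T1)** A 5-dimensional $h$-cobordism rel boundary with fundamental group $\mathbb Z_2$ is a product [FQ, Theorem 7.1A].

**(T2)** Consider simply connected 4-manifolds with boundary $S^3$. If two of them have equal $\operatorname{ks}$, every isometry of their forms is induced by a homeomorphism that is the identity on $S^3$ [FQ, Theorem 10.1]. A self-homeomorphism that is the identity on $S^3$ and on $H_2$ is isotopic to the identity rel boundary [Qui, GGHKP, OP].

**(T3)** Closed oriented 4-manifolds with finite cyclic fundamental group are classified by that group, the intersection form on $H_2/\text{torsion}$, $\operatorname{ks}$, and the $w_2$-type [HK, Theorem C]. The $w_2$-type records whether the manifold and its universal cover are spin.

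**(T4)** Let $M$ be a 4-manifold with $\pi_1M=\mathbb Z_2$. Let $k,g\in\pi_2M$ satisfy $\lambda(k,k)=0$ and $\lambda(k,g)=1$. Suppose $k$ is *not characteristic*, meaning that $k\cdot y\ne y\cdot y$ for some $y\in H_2(M;\mathbb Z_2)$. Then $k$ is represented by an embedded sphere with trivial normal bundle and a geometrically dual immersed sphere. Surgery on it preserves $\pi_1$ and replaces $\pi_2$ by $(\Lambda k)^\perp/\Lambda k$.

This is [FQ, Theorem 10.5] with Stong's correction [Sto]; see also [KPRT, Theorems 1.2 and 1.6]. To check the hypotheses there, represent $k$ by a framed immersion. Its self-intersection invariant vanishes, because twice that invariant is $\lambda(k,k)$. Every class in $H_2(M;\mathbb Z_2)$ is represented by a map of $\mathbb{RP}^2$, because the quotient by the spherical classes is $H_2(\mathbb Z_2;\mathbb Z_2)$. So the sphere is not $r$-characteristic in Stong's sense, and its Kervaire–Milnor invariant vanishes.

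**(T5)** Let $\tau$ be the involution of a 4-dimensional double branched cover $Z$, with fixed surface $S$. Then
$$x\cdot\tau x\equiv x\cdot S\pmod 2\qquad\text{for all }x\in H_2(Z),$$
because intersection points away from $S$ occur in pairs. If $Z$ is closed, the normal Euler number of $S$ in $Z$ is $\sigma(H_2(Z)^+)-\sigma(H_2(Z)^-)$. This is the $G$-signature theorem; see [GKS] for the topological category.

**(T6)** Let $F,F'$ be nonorientable surfaces with the same boundary circle. Every isometry $H_1(F;\mathbb Z_2)\to H_1(F';\mathbb Z_2)$ of intersection forms is induced by a homeomorphism that is the identity on the boundary [GP].

### Reduction to the case $\partial N=S^3$

Suppose $N$ is closed, and fix a ball in it. By the annulus theorem, any surface can be isotoped to meet this ball in its equatorial disc. Given $\varphi\colon F\to F'$, apply this to product neighbourhoods of a disc in $F$ and of its image in $F'$. Then $\varphi$ becomes the identity on the equatorial disc.

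Removing the ball gives $\mathbb Z_2$-surfaces bounded by the unknot, with the same $L_F$ and $\psi$. Conversely, such surfaces, and isotopies of them rel boundary, can be capped off. So in Sections 3–6 we assume $\partial N=S^3$.

## 3. The lattice of a surface

Let $p\colon\Sigma\to N$ be the branched cover, and identify $F$ with its preimage. Let $\nu\subset\Sigma$ be a normal disc bundle of $F$ on which $\tau$ acts as $-1$. We take it to extend a fixed normal bundle of $K\subset\Sigma_K$. The closure $\tilde X$ of $\Sigma\setminus\nu$ is the universal cover of the exterior $X$ of $F$.

Write $F$ as a disc $D$ with bands $B_j=\alpha_j\times[-1,1]$ for $j=1,\dots,h$, where the cocore arcs $\alpha_j$ have their endpoints on $K$. Put
$$C=\tilde X\cup\nu|_D,\qquad Y=\partial C,\qquad V=H_2(C),\qquad H=H_2(\Sigma).$$
The manifolds $\tilde X$, $C$ and $\Sigma$ are simply connected with connected boundary. Their reduced homology is therefore free abelian and concentrated in degree 2.

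Restriction $\partial\colon H^*=H^2(\Sigma)\to T$ identifies $H^*/H$ with $T$. The group $T$ has odd order and $\tau$ acts on it as $-1$, so **$1-\tau$ is invertible on $T$**.

We obtain $\Sigma$ from $C$ by attaching the 3-handles $\nu|_{B_j}=\alpha_j\times D^3$, where $D^3=[-1,1]\times D^2$. Thus $Y$ is $\Sigma_K$ with $2h$ balls removed and the tubes $\alpha_j\times S^2$ added. The classes $r_j$ of the attaching spheres are fixed by $\tau$ and form a basis of $R=H_2(Y)$. Since $H_3(\Sigma)=0$, there is an exact sequence
$$0\to R\to V\to H\to0,$$
and $R$ is the radical of $V$. We identify $H^*$ with the annihilator of $R$ in $V^*=H^2(C)$. Note that $(1-\tau)V^*\subset H^*$.

Orient $D$, and define the $\tau$-invariant map $\kappa\colon V\to\mathbb Z$ by $\kappa(v)=v\cdot D$.

**Lemma 3.1.**

1. *$V$ is $\Lambda$-free, and $H\cong\mathbb Z_-^h\oplus\Lambda^{b_2(N)}$.*
2. *The transfer $t\colon H_2(N)\to H^+$ is an isomorphism that doubles the form. The map $p_*\colon H\to H_2(N)$ is onto, with kernel $L=H^-$.*
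3. *$\kappa$ is onto with kernel $H_2(\tilde X)$, and $\kappa(R)=2\mathbb Z$.*

*Proof.* By excision, the homology of the pair $(\tilde X,\tilde X\cap\nu|_D)$ is $V$, concentrated in degree 2. The action on this pair is free, so its chain complex is equivalent to a bounded complex of free $\Lambda$-modules. Hence the Tate groups of $V$ vanish, and $V$ is free. By (A), $H\cong\mathbb Z_-^h\oplus\Lambda^m$ for some $m$. In particular $H^+=(1+\tau)H$. The identities $tp_*=1+\tau$ and $p_*t=2$ now give part 2, and also $m=b_2(N)$.

The exact sequence of $(C,\tilde X)$ gives the first assertion of part 3. The sphere $r_j$ meets $D$ once on each side of $B_j$. The two signs are opposite exactly when the orientation of $D$ extends over $B_j$. As $F$ is nonorientable, $\kappa(R)=2\mathbb Z$. ∎

This proves the rank formula in (1). For the signature formula, glue $\Sigma$ to the reversed branched cover of a Seifert surface pushed into $D^4$, and apply (T5). The Euler number upstairs is $e/2$.

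For $x\in H^*\cong H_2(\Sigma,\Sigma_K)$ we have $p_*x\in H_2(N,S^3)=H_2(N)$. Write $x=\frac12tp_*x+x^-$, where $x^-=\frac12(1-\tau)x$.

**Lemma 3.2.** *The formula $\iota(x^-)=(p_*x\bmod2,\ \partial x)$ defines a marking of $L$. For two surfaces $F,F'$, restriction to $L$ gives a bijection from the equivariant isometries $A\colon H\to H'$ with $p'_*A=p_*$ and $\partial'A=\partial$ to the isomorphisms of marked lattices $L\to L'$.*

Here isometries are extended rationally to dual lattices.

*Proof.* Since $L$ is primitive, $x\mapsto x^-$ maps $H^*$ onto $L^*$. Its kernel is $H^+$, because $\tau x=x$ forces $\partial x=0$. By Lemma 3.1, the map $(p_*\bmod2,\partial)\colon H^*\to\mathcal D$ is onto with kernel $H^+\oplus L$. So $\iota$ is a well-defined isomorphism $L^*/L\to\mathcal D$. It is an isometry because
$$x^-\cdot y^-=x\cdot y-\tfrac12\,p_*x\cdot p_*y.$$

Moreover, $H^*$ consists of the sums $\frac12t(u)+l$ with $u\in H_2(N)$ and $l\in L^*$ such that $u\bmod2$ is the first coordinate of $\iota(l)$. The map $\partial$ is the second coordinate, and $H=\ker\partial$. This recovers $(H,\tau,p_*,\partial)$ functorially from $(L,\iota)$. ∎

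A homeomorphism of $N$ that is the identity on $S^3$ and carries $F$ to $F'$ has a lift that is the identity on $\Sigma_K$. So the marked lattice $L_F$ is an isotopy invariant.

Next we recall the Smith homomorphism. Given an integral 1-cycle $\gamma$ in $F$, choose a 2-chain $\Delta$ in $\Sigma$ with boundary $\gamma$. Put
$$\psi(\gamma)=[\Delta-\tau\Delta]\in L/(1-\tau)H.$$
This is independent of $\Delta$, is additive, and vanishes on boundaries in $F$. The target has exponent two, so $\psi$ is defined on $H_1(F;\mathbb Z_2)$. It is natural under equivariant homeomorphisms.

**Lemma 3.3.**

1. *$\psi$ is an isometry of mod 2 intersection forms. Consequently $L$ is odd and $L/(1-\tau)H=\bar L$.*
2. *Let $\alpha\subset F$ be a union of disjoint proper arcs or circles $\alpha_j$, with meridian spheres $r_j$ in $\Sigma$. If $y\in L$ represents $\psi(\gamma)$ and $\tilde y\in H_2(\Sigma\setminus\alpha)$ lifts $y$, then*
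$$(1+\tau)\tilde y\equiv\sum_j(\gamma\cdot\alpha_j)\,r_j\pmod{\langle 2r_j\rangle}.$$

*Proof.* For $x\in L$ and $y\in H$ we have $x\cdot(1-\tau)y=2\,x\cdot y$. So the mod 2 form descends to $L/(1-\tau)H$.

By linearity we may work with simple closed curves. Given such a curve $\gamma$, choose a unit section of $\nu|_\gamma$. Take $\Delta$ to be the radial annulus out to this section, followed by an immersed disc in $\tilde X$. Then $S_\gamma=\Delta\cup-\tau\Delta$ is an invariant immersed sphere. It meets $\nu$ in an interval bundle over $\gamma$.

For transverse curves $\gamma,\gamma'$, choose the sections to be linearly independent at the crossings. Inside $\nu$, the spheres $S_\gamma$ and $S_{\gamma'}$ then meet transversely, once for each crossing. Outside $\nu$, their intersections are paired by $\tau$. So $\psi$ preserves the forms and is injective. Both sides have dimension $h$, which proves part 1.

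In part 2, the left side modulo $\langle 2r_j\rangle$ depends only on the class of $y$ in $\bar L$. So we may take $y=[S_\gamma]$. Near a point of $\gamma\cap\alpha_j$, choose coordinates $(a,b,u,v)$ in which $\tau=(a,b,-u,-v)$, the curve $\alpha_j$ is the $a$-axis, and $S_\gamma$ is the $(b,u)$-plane. Push $S_\gamma$ off $\alpha_j$ in the positive $v$-direction. Applying $\tau$ to the result gives the oppositely oriented push-off in the negative $v$-direction. The sum of the two contributes $\pm r_j$ at this point, and cancels away from the crossings. ∎

## 4. Filling in a Lagrangian

**Proposition 4.1.** *Let $M$ be a closed 4-manifold with $\pi_1M=\mathbb Z_2$ and $\operatorname{ks}M=0$. Let $G\subset\pi_2M$ be a $\Lambda$-direct summand of half rank on which $\lambda$ vanishes. Suppose that $G\cong\mathbb Z_-\oplus\Lambda^r$, and that $G\otimes_\Lambda\mathbb Z_2\to H_2(M;\mathbb Z_2)$ is injective. Then $M$ bounds a 5-manifold $W$ such that $\pi_1M\to\pi_1W$ is an isomorphism and $\pi_2M\to\pi_2W$ is onto with kernel $G$.*

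*Proof.* Let $z$ generate the summand $\mathbb Z_-$. Its image in $H_2(M;\mathbb Z_2)$ is nonzero. We use induction on $r$.

Suppose $r=0$. Then $\chi(\tilde M)=4$, so $b_2(M)=0$. Hence $w_2(M)$ vanishes on integral classes, and $\tilde M$ is spin. Consider
$$E_1=S^2\times S^2/(-1,-1),\qquad E_2=S^2\times S^2/(-1,\text{reflection}).$$
These are the sphere bundles of $3\eta$ and $\eta\oplus\mathbb R^2$ over $\mathbb{RP}^2$, where $\eta$ is the tautological line bundle. Their total Stiefel–Whitney classes are $(1+a)^6$ and $(1+a)^4$, where $a$ is the pullback of $w_1(\eta)$ and $a^2\ne0$. So $E_2$ is spin and $E_1$ is not. By (T3), $M$ is homeomorphic to one of them.

The class $z$ is primitive and isotropic, so up to sign it is a factor of $S^2\times S^2$. In $E_1$, each factor is the fibre of a linear sphere bundle structure over $\mathbb{RP}^2$. In $E_2$, the first factor double covers a projective plane, so it vanishes in $H_2(E_2;\mathbb Z_2)$. There $z$ must be the second factor, which is the fibre. In both cases we take $W$ to be the associated $D^3$-bundle.

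Now suppose $r>0$, and let $k$ generate one of the summands $\Lambda$. The classes $k$ and $k+z$ differ in $H_2(M;\mathbb Z_2)$. Replacing $k$ by $k+z$ if necessary, we may therefore assume that $k$ is not characteristic. Since $\Lambda k$ is a free summand of $\pi_2M$ and $\lambda$ is nonsingular, $k$ has an algebraic dual.

Use (T4) to do surgery on $k$. Call the result $M_1$ and the trace $W_0$. Then
$$\pi_2W_0=\pi_2M/\Lambda k,\qquad H_2(W_0;\mathbb Z_2)=H_2(M;\mathbb Z_2)/\langle k\rangle.$$
The submodule $G_1=G/\Lambda k$ is an isotropic half-rank summand of $\pi_2M_1=(\Lambda k)^\perp/\Lambda k$. The group $G_1\otimes_\Lambda\mathbb Z_2$ injects into $H_2(W_0;\mathbb Z_2)$, and hence into $H_2(M_1;\mathbb Z_2)$.

By induction, $(M_1,G_1)$ has a filling $W_1$. Put $W=W_0\cup W_1$. The Mayer–Vietoris sequence of the universal covers gives $\pi_2W=\pi_2W_0/G_1=\pi_2M/G$. ∎

## 5. Uniqueness

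**Theorem 5.1.** *Let $F,F'\subset N$ be $\mathbb Z_2$-surfaces with boundary $K$, and let $\varphi\colon F\to F'$ be a homeomorphism that is the identity on $K$. Let $A\colon H\to H'$ be an equivariant isometry with $\partial'A=\partial$ and $A\psi=\psi'\varphi_*$. Then there is an equivariant homeomorphism $\Sigma\to\Sigma'$ that is the identity on $\Sigma_K$, restricts to $\varphi$, and induces $A$.*

*Proof.* Use $\varphi$ to transport the oriented disc $D$ and the bands $B_j$ to $F'$. Primes denote objects associated with $F'$.

**Step 1: the normal bundles.** We want an orientation-preserving bundle isometry $\Psi\colon\nu\to\nu'$ that covers $\varphi$ and is the identity over $K$. It exists over the bands. The obstruction to extending it over $D$ is the normal Euler number of $F\cup F'$ in $\Sigma\cup_{\Sigma_K}-\Sigma'$. This vanishes by (T5), because $A$ is an equivariant isometry.

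For each $j$ we may *twist $\Psi$ along $\alpha_j$*, as follows. Take the automorphism of $\nu|_{B_j}$ that makes one full rotation of the fibres as $\alpha_j$ is traversed. Extend it by the identity over $K$ and the other bands. Its degree on $\partial D$ is zero. Indeed, the two sides of $B_j$ are traversed either in opposite directions with the same fibre orientation, or in the same direction with opposite fibre orientations. So the automorphism extends over $D$, and we may compose $\Psi$ with it.

The map $\Psi$ and the identity of $\Sigma_K$ define an equivariant homeomorphism $g\colon Y\to Y'$. We use $g$ to identify $R$ with $R'$. Twisting does not change this identification. Also $\kappa=\kappa'$ on $R$, since both are computed by intersecting with $\partial D$ in $Y$.

**Step 2: lifting $A$.** We construct an equivariant isometry $\tilde A\colon V\to V'$ that induces $A$ and satisfies
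$$\tilde A|_R=\mathrm{id},\qquad \kappa'\tilde A=\kappa,\qquad (\tilde A^*\xi)|_Y=g^*(\xi|_{Y'})\ \text{ for all }\xi\in V'^*. \tag{2}$$

By (A), choose a basis $e_1,\dots,e_n$ of $V$ with $(1+\tau)e_j=r_j$ for $j\le h$. Let $e_j'\in V'$ be a lift of $A[e_j]$. We adjust these lifts by elements of $R$.

- For $j\le h$, Lemma 3.3(2) and $A\psi=\psi'\varphi_*$ give $(1+\tau)e'_j\equiv r_j\pmod{2R}$. Adjust $e'_j$ so that $(1+\tau)e'_j=r_j$. Then $\kappa'(e'_j)=\frac12\kappa(r_j)=\kappa(e_j)$.
- For $j>h$, (T5) gives $\kappa'(e'_j)\equiv e'_j\cdot\tau e'_j=e_j\cdot\tau e_j\equiv\kappa(e_j)\pmod2$. Since $\kappa'(R)=2\mathbb Z$, we can adjust $e'_j$ so that $\kappa'(e'_j)=\kappa(e_j)$.

Set $\tilde Ae_j=e'_j$. This map induces $A$ and is the identity on the radical $R$, so it is an isometry. It satisfies the first two conditions in (2).

For the third, let $\Omega=\Sigma_K\cup\bigcup_j\nu|_{B_j}$. Up to homotopy, $\Omega$ is obtained from $\Sigma_K$ by attaching 1-cells, and from $Y$ by attaching 3-cells. So there is an exact sequence
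$$0\to T=H^2(\Omega)\to H^2(Y)\to R^*.$$
The difference of the two sides of the third condition maps to zero in $R^*$. It therefore defines a $\Lambda$-linear map $V'^*\to T$. This map vanishes on $H'^*$, because $\partial'A=\partial$ and $g$ extends to a map $\Omega\to\Omega'$ that is the identity on $\Sigma_K$. Since $(1-\tau)V'^*\subset H'^*$ and $1-\tau$ is invertible on $T$, the map is zero.

The same $\tilde A$ satisfies (2) for all twists of $\Psi$.

**Step 3: a unimodular lattice.** Let $Z=C\cup_g-C'$ and $P=H_2(Z)=H^2(Z)$. Write $i\colon V\to P$ and $i'\colon V'\to P$ for the inclusion maps, and $\rho\colon P\to V^*$ and $\rho'\colon P\to V'^*$ for the restriction maps. The maps $i,i'$ are injective, with $\ker\rho=i'V'$ and $\ker\rho'=iV$. By Mayer–Vietoris, $(\rho,\rho')$ has kernel $R$, and its image consists of the pairs that agree on $Y$.

Put
$$\Gamma=\{iv-i'\tilde Av:v\in V\},\qquad\text{so that}\qquad\Gamma^\perp=\{x\in P:\rho x=\tilde A^*\rho'x\}.$$
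The submodule $\Gamma$ is isotropic, because $\tilde A$ is an isometry and the orientation of $C'$ is reversed. By (2), the sequence
$$0\to R\to\Gamma^\perp\xrightarrow{\ \rho\ }V^*\to0 \tag{3}$$
is exact. In particular, pairing with $R$ gives a surjection $\Gamma^\perp\to R^*$.

Let $\bar\Gamma$ be the primitive closure of $\Gamma$. We claim that $\rho$ maps $\bar\Gamma$ isomorphically onto $H^*$. We have $\rho\Gamma=H$, so $\rho\bar\Gamma\subset H^*$. Also $\bar\Gamma\cap R=0$, because $\bar\Gamma$ is orthogonal to $\Gamma^\perp$.

For surjectivity, let $x\in\Gamma^\perp$ satisfy $\rho x\in H^*$. Then $ax\in\Gamma+r$ for some integer $a>0$ and some $r\in R$. Pairing with $\Gamma^\perp$ shows that $r\in aR$. So $x-r/a$ lies in $\bar\Gamma$ and has the same image as $x$. This proves the claim.

Hence the quotient $U=\Gamma^\perp/\bar\Gamma$ fits into an exact sequence
$$0\to R\to U\to R^*\to0,$$
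where the map $U\to R^*$ is given by the form. It follows that $U$ is unimodular. The involution $\tau$ is trivial on $R$ and on $R^*$, so it is trivial on the torsion-free group $U$.

**Step 4: making $U$ even.** Let $\beta_j\subset Y$ be an embedded loop that runs along the fixed arc $\alpha_j\times\{1\}\subset\partial D$ and otherwise avoids the tubes. The map $g|_{\beta_j}$ does not depend on $\Psi$.

Choose $\xi'\in V'^*$ that restricts to the Poincaré dual of $g\beta_j$. This is possible because $H_1(C')=0$. By (2), the class $\xi=\tilde A^*\xi'$ restricts to the Poincaré dual of $\beta_j$. Represent the duals of $\xi$ and $\xi'$ by immersed discs in $C$ and $C'$, bounded by $\beta_j$ and $g\beta_j$.

For every twist of $\Psi$, the union of these two discs is an immersed sphere representing a class $x_j\in\Gamma^\perp$. Since $x_j\cdot r_k=\pm\delta_{jk}$, the classes $x_j$ and $r_j$ generate $U$.

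The parity of $x_j\cdot x_j$ is that of the normal Euler number of this sphere. Along the fixed arc, the normal planes of $\beta_j$ in $Y$ are the fibres of $\nu$. So twisting along $\alpha_j$ changes this Euler number by $\pm1$, while twisting along $\alpha_k$ for $k\ne j$ leaves it unchanged. We twist $\Psi$ so that every $x_j\cdot x_j$ is even. Then $U$ is even.

**Step 5: the Lagrangian.** The fixed set of $\tau$ on $Z$ is the sphere $S=D\cup-D'$. Its normal bundle is trivial, since $\Psi$ is defined over $D$. We have $\rho S=\kappa$ and $\rho'S=\kappa'$, so $S\in\Gamma^\perp$ by (2).

For $u\in U$, (T5) gives $u\cdot S\equiv u\cdot\tau u=u\cdot u\equiv0\pmod2$. As $U$ is unimodular, the image of $S$ in $U$ is $2u_1$ for some $u_1$, and $u_1\cdot u_1=0$. The image of $u_1$ in $R^*$ is $\frac12\kappa|_R$, which is primitive by Lemma 3.1(3).

Choose $u_2,\dots,u_h\in U$ so that $u_1,\dots,u_h$ map to a basis of $R^*$. Let $s_1,\dots,s_h$ be the dual basis of $R$. The elements
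$$u_j-\sum_{k<j}(u_k\cdot u_j)\,s_k-\tfrac12(u_j\cdot u_j)\,s_j\qquad(j=1,\dots,h)$$
span an isotropic complement to $R$ in $U$ that contains $u_1$.

Let $\hat G\subset\Gamma^\perp$ be the preimage of this complement. It is isotropic and contains $S$. It is a $\Lambda$-submodule because $\tau$ is trivial on $U$. By (3), $\rho\colon\hat G\to V^*$ is an isomorphism, and hence so is $\rho'\colon\hat G\to V'^*$. Therefore
$$P=iV\oplus\hat G=i'V'\oplus\hat G. \tag{4}$$

**Step 6: the $h$-cobordism.** The map $\Psi$ and the identity of $\Sigma_K$ also give an equivariant homeomorphism $\partial\tilde X\to\partial\tilde X'$. Use its quotient to form $M=X\cup-X'$. The double cover $\tilde M=\tilde X\cup-\tilde X'$ is simply connected, so $\pi_1M=\mathbb Z_2$. Also $\operatorname{ks}M=2\operatorname{ks}N=0$.

The exterior of $S$ in $Z$ is $\tilde X\cup\tilde X'$, glued along the whole boundary except the solid torus $D\times S^1$. Filling this gap with $(D\times I)\times S^1$ produces $\tilde M$. So $\tilde M$ is obtained from $Z$ by surgery on $S$, and
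$$\pi_2M=S^\perp/\mathbb ZS.$$

Put $G=\hat G/\mathbb ZS$. By Lemma 3.1(3), $iV\cap S^\perp=\pi_2X$, and likewise for $X'$. So (4) gives
$$\pi_2M=\pi_2X\oplus G=\pi_2X'\oplus G. \tag{5}$$

We check the hypotheses of Proposition 4.1. The submodule $G$ is an isotropic summand of half rank. Since $\kappa$ is onto, $S$ is a primitive invariant element of the free module $\hat G\cong V^*$. By (A), $G\cong\mathbb Z_-\oplus\Lambda^{n-1}$. Finally, the spectral sequence of the universal cover gives an exact sequence
$$H_3(\mathbb Z_2;\mathbb Z_2)\to\pi_2M\otimes_\Lambda\mathbb Z_2\to H_2(M;\mathbb Z_2).$$
By naturality, the first map factors through $\pi_2X\otimes_\Lambda\mathbb Z_2$. So by (5), $G\otimes_\Lambda\mathbb Z_2$ injects into $H_2(M;\mathbb Z_2)$.

Let $W$ be the filling given by Proposition 4.1. The pair $(\tilde W,\tilde M)$ is 2-connected, so $H_j(\tilde W)=0$ for $j\ge3$ by duality. By (5), the inclusions of $X$ and $X'$ into $W$ are homotopy equivalences. By (T1), our boundary identification extends to a homeomorphism $X\to X'$.

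Lift this homeomorphism and extend it by $\Psi$. This gives an equivariant homeomorphism $\Phi\colon\Sigma\to\Sigma'$ that is the identity on $\Sigma_K$ and restricts to $\varphi$.

It remains to compute $\Phi_*$. Let $v\in\pi_2X=\ker\kappa$. Then $\tilde Av\in\pi_2X'$, and $iv-i'\tilde Av\in\Gamma\subset\hat G$. So $v$ and $\tilde Av$ agree in $\pi_2W$, which means that $\Phi_*v=\tilde Av$. The image of $\ker\kappa$ has finite index in $H$, because $\kappa(R)\ne0$. Hence $\Phi_*=A$. ∎

**Proof of Theorem B.** Necessity follows from the naturality of $\iota$ and $\psi$. Conversely, Lemma 3.2 extends the given isomorphism to an isometry $A$ as in Theorem 5.1, with $p'_*A=p_*$. The resulting homeomorphism descends to a homeomorphism of $N$ that extends $\varphi$ and is the identity on $S^3$. It is the identity on $H_2(N)$ because $p_*$ is onto. By (T2), it is isotopic to the identity rel boundary. ∎

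**Proof of injectivity in Theorem A.** By Lemma 3.3, an isomorphism $L_F\to L_{F'}$ induces an isometry $H_1(F;\mathbb Z_2)\to H_1(F';\mathbb Z_2)$. Realise it by a homeomorphism $\varphi$ using (T6), and apply Theorem B. ∎

## 6. Existence

The first lemma is a marked form of the classical stable equivalence of lattices with the same discriminant form; compare [Dur].

**Lemma 6.1.** *For any marked lattices $L,L_0$, there are diagonal unimodular lattices $I,I_0$ such that $L\oplus I\cong L_0\oplus I_0$ as marked lattices.*

*Proof.* Let $U=\{(x,y)\in L^*\oplus L_0^*:\iota x=\iota_0y\}$, with the form $x\cdot x'-y\cdot y'$. This form is integral. The lattice $U$ contains $L\oplus L_0$ with index $|\mathcal D|$, so it is unimodular.

The subgroup $\Delta=\{(y,0,y):y\in L_0\}$ of $L_0\oplus U$ is isotropic, and the form induces a surjection $U\to\Delta^*$. So a basis of $\Delta$, together with dual elements, spans a unimodular sublattice $U_1$. Write $L_0\oplus U=L_1\oplus U_1$ orthogonally.

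The annihilator of $\Delta$ in the dual lattice is $L_1^*\oplus\Delta$. Explicitly, it is $\{(y,x,y):\iota x=\iota_0y\}$. The map $(y,x,y)\mapsto x$ is onto $L^*$, has kernel $\Delta$, and preserves forms and markings. Hence $L_1\cong L$ as marked lattices.

Finally, add $\langle1\rangle\oplus\langle-1\rangle$ to both sides. Odd indefinite unimodular lattices are diagonal [MH], so the lemma follows. ∎

**Proposition 6.2.** *Let $F\subset N$ be a $\mathbb Z_2$-surface with boundary $K$. Suppose $L_F\cong L_1\oplus\langle\varepsilon\rangle$ as marked lattices, where $\varepsilon=\pm1$ and $L_1$ is odd. Then $L_1$ is the marked lattice of a $\mathbb Z_2$-surface in $N$ with boundary $K$.*

*Proof.* Let $x$ generate $\langle\varepsilon\rangle$, and write $H=Q\oplus\mathbb Zx$ orthogonally. Then $Q^-=L_1$ and $Q^+=H^+$.

**Step 1: removing a crosscap.** Represent $\psi^{-1}(x)$ by a simple closed curve $\gamma\subset F$. By Lemma 3.3, $\gamma$ is one-sided. Its complement is nonorientable because $L_1$ is odd. Let $B\subset F$ be a Möbius band neighbourhood of $\gamma$, so that $\nu|_B\cong S^1\times D^3$. Let $C_\gamma$ be the closure of $\Sigma\setminus\nu|_B$.

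Make the same construction for a projective line in the standard $\mathbb{RP}^2\subset S^4$ whose branched cover has form $\langle\varepsilon\rangle$. Call the result $C_{\rm st}$. The two disc bundles over the Möbius bands are isomorphic by an orientation-preserving bundle isometry. Use one to form
$$\Sigma^\sharp=C_\gamma\cup-C_{\rm st},\qquad N^\sharp=\Sigma^\sharp/\tau.$$

The fixed surface $F^\sharp$ is $F$ with $B$ replaced by a disc. Its exterior in $\Sigma^\sharp$ is the union of two simply connected pieces along a connected set, so it is simply connected. Hence $N^\sharp$ is simply connected, and $F^\sharp\subset N^\sharp$ is a $\mathbb Z_2$-surface with boundary $K$. We have $\operatorname{ks}N^\sharp=\operatorname{ks}N$. By Novikov additivity, $\sigma(\Sigma^\sharp)=\sigma(\Sigma)-\varepsilon=\sigma(Q)$.

**Step 2: the homology of $\Sigma^\sharp$.** Put $V_\gamma=H_2(C_\gamma)$, and let $r$ be the meridian sphere of $\gamma$. There is an exact sequence
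$$0\to\mathbb Zr\to V_\gamma\to H\to0.$$
By Lemma 3.3, a lift $\tilde y$ of $y\in L_F$ satisfies $(1+\tau)\tilde y\equiv(y\cdot x)\,r\pmod{2r}$.

The module $Q$ is a sum of copies of $\mathbb Z_-$ and $\Lambda$, so this congruence lets us lift it equivariantly to $V_\gamma$. Likewise, $x$ has a lift $u$ with $(1+\tau)u=r$. Thus
$$V_\gamma=Q\oplus\Lambda u\quad\text{orthogonally},\qquad\lambda(u,u)=\varepsilon(1-\tau).$$
In the same way, $H_2(C_{\rm st})\cong\Lambda$. With $P=H_2(\Sigma^\sharp)$, excision and duality give an exact sequence
$$0\to V_\gamma\to P\to H^2(C_{\rm st})\cong\Lambda\to0. \tag{6}$$

For $\xi\in V_\gamma^*=H^2(C_\gamma)$ we have
$$\xi|_{\Sigma_K}=\partial(\xi|_Q), \tag{7}$$
where $Q^*$ is regarded as a summand of $H^*$. Indeed, both sides are $\Lambda$-linear maps to $T$, and they agree on $H^*\supset(1-\tau)V_\gamma^*$.

Now $P$ is the kernel of the restriction $P^*\to T$. By (7), each element of $P$ restricts to an element of $Q\subset Q^*$. So $P=Q\oplus J$, where $J=Q^\perp$. Applying (7) to $J^*$ shows that $J$ is unimodular. Its signature is zero, and by (6) it has a $\Lambda$-basis $u,f$.

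**Step 3: a basis of $J$.** We arrange that $\lambda(u,f)=1$ and $\lambda(f,f)=0$. Setting $\tau=\pm1$ in the Gram matrix of $\lambda$ gives two unimodular integer matrices. Up to a positive factor, they represent the forms on $J^\pm$.

At $\tau=1$ the entry $\lambda(u,u)$ vanishes. So $\lambda(u,f)$ takes the value $\pm1$ there, and $\sigma(J^+)=0$. After changing the sign of $f$ if necessary and adding an integer multiple of $u$, we have $\lambda(u,f)=1$.

Since $\sigma(J^-)=0$ too, the determinant at $\tau=-1$ is $-1$. So $\lambda(f,f)$ vanishes at $\tau=-1$, which means that $\lambda(f,f)=a(1+\tau)$ for some $a\in\mathbb Z$.

Choose $c\in\Lambda$ with $c(1)=-a$, and with $c(-1)=0$ if $a$ is even and $c(-1)=-\varepsilon$ if $a$ is odd. Evaluating at $\tau=\pm1$ shows that
$$\lambda(f+cu,f+cu)=a(1+\tau)+2c+\varepsilon c^2(1-\tau)=0,\qquad\lambda(u,f+cu)\in\{1,\tau\}.$$
Replace $f$ by $f+cu$ or by $\tau(f+cu)$ accordingly.

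**Step 4: surgery.** Choose $y\in L_1$ with $y\cdot y$ odd, and put $g=u+y$. Then
$$\lambda(f,g)=1,\qquad\lambda(g,g)=(\varepsilon+y\cdot y)(1-\tau)\in2\Lambda.$$
By (T5), both $f$ and $g$ have even intersection with $F^\sharp$. Let $X^\sharp$ be the exterior of $F^\sharp$ in $N^\sharp$. Since $F^\sharp$ is nonorientable, $H_2(\Sigma^\sharp,\tilde X^\sharp)=\mathbb Z_2$, and this group is detected by that intersection number. So $f$ and $g$ lift to $\pi_2X^\sharp$. The class $g$ shows that $f$ is not characteristic there.

By (T4), we can do surgery on $f$ inside $X^\sharp$ without changing its fundamental group. This turns $N^\sharp$ into a simply connected manifold $N^\flat$ with $\operatorname{ks}N^\flat=\operatorname{ks}N$, in which $F^\sharp$ is still a $\mathbb Z_2$-surface.

The new branched cover has second homology $(\Lambda f)^\perp/\Lambda f=Q$. Classes in $Q^*\subset P^*$ vanish on $\Lambda f$, so they extend over the trace of the surgery. By (7), the new boundary map is therefore $\partial|_{Q^*}$.

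The two transfers give isomorphisms $H_2(N^\flat)\cong Q^+=H^+\cong H_2(N)$, whose composite is an isometry. By (T2), it is induced by a homeomorphism $N^\flat\to N$ that is the identity on $S^3$. The image of $F^\sharp$ is a $\mathbb Z_2$-surface in $N$. Its maps $p_*=t^{-1}(1+\tau)$ and $\partial$ are the restrictions to $Q^*$ of those of $F$. So its marked lattice is $L_1$. ∎

**Proof of surjectivity in Theorem A.** A Seifert surface of $K$, pushed into a collar of $\partial N$, has infinite cyclic knot group. Its connected sum with a standard projective plane is a $\mathbb Z_2$-surface $F_0$. Further connected sums with standard projective planes add summands $\langle\pm1\rangle$ to the marked lattice.

Let $L$ be an odd marked lattice. By Lemma 6.1 with $L_0=L_{F_0}$, the lattice $L\oplus I$ is realised for some diagonal unimodular $I$. Remove the summands of $I$ one at a time using Proposition 6.2. ∎

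## 7. Proofs of the corollaries

**Proof of Corollary C.** Here $\mathcal D=0$, so marked lattices are just unimodular lattices. The unknotted surfaces realise exactly the diagonal ones. An odd unimodular lattice is diagonal if it is indefinite or has rank at most 8 [MH]. If $F$ is smooth then so is $\Sigma$, and a definite $L_F$ is diagonal by Donaldson's theorem [Don]. The numbers of odd positive definite unimodular lattices are listed in [CS, Table 2.2]. ∎

**Proof of Corollary D.** We use the following consequence of [Nik, Corollary 1.9.4 and Theorem 1.14.2]. Let $E,E'$ be even indefinite lattices of the same rank $n$ and the same signature. Suppose that each odd primary part of $E^*/E$ has at most $n-2$ generators, and that its 2-primary part has fewer than $n$ generators. Then every isometry between their discriminant quadratic forms is induced by an isometry $E\to E'$.

Let $L,L'$ be the marked lattices of the two surfaces. By (1), they are indefinite, and they have the same signature and the same rank $n=h+b_2(N)$. Let $E\subset L$ be the even sublattice of index two. Let $\mathcal A=E^*/E$, with bilinear form $b$ and quadratic form $q\colon\mathcal A\to\mathbb Q/2\mathbb Z$. The odd part of $\mathcal A$ is $T$. Its 2-primary part has at most $b_2(N)+2<n$ generators. So Nikulin's hypotheses hold.

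Let $v$ generate $L/E$. Then $q(v)=1$, and $v^\perp=L^*/E$ has index two in $\mathcal A$. For $a\in v^\perp$ we have $q(a+v)=q(a)+1$. So $(\iota,q)$ identifies $v^\perp$ with
$$\{(d,s)\in\mathcal D\times\mathbb Q/2\mathbb Z:\ s\equiv d\cdot d\bmod\mathbb Z\},$$
where addition is given by $(d,s)+(d',s')=(d+d',\,s+s'+2\,d\cdot d')$. This description does not depend on $L$. It gives an isometry $\theta\colon v^\perp\to v'^\perp$ that respects markings and sends $v$ to $v'$.

We extend $\theta$ over $\mathcal A$. Pick $w\in\mathcal A\setminus v^\perp$. Pick $w'\in\mathcal A'$ with $b(w',\theta a)=b(w,a)$ for all $a\in v^\perp$. In the Gauss sum of $q$, the terms from $v^\perp$ cancel in pairs, so
$$\sum_{a\in\mathcal A}e^{\pi iq(a)}=e^{\pi iq(w)}\sum_{a\in v^\perp}e^{\pi i(q(a)+2b(w,a))}.$$
By Milgram's formula [MH, Appendix 4], the left side is nonzero and is the same for $\mathcal A$ and $\mathcal A'$. Hence $q(w)=q(w')$.

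The elements $2w'$ and $\theta(2w)$ pair identically with $v'^\perp$, so they differ by $0$ or $v'$. They have the same $q$-value, so they are equal. Thus $w\mapsto w'$ extends $\theta$ to an isometry $\mathcal A\to\mathcal A'$.

Nikulin's theorem lifts this to an isometry $E\to E'$. The lift carries $L$ to $L'$ and respects the markings. Now apply Theorem A. ∎

**Proof of Corollary E.** The first statement is immediate from Theorem A. If $T=0$, use the lattice $\langle1\rangle$.

Suppose $T$ is cyclic of odd order $d$, with a generator of self-linking $a/d$. Choose $\varepsilon=\pm1$ with $\varepsilon d\equiv1\pmod4$. For an odd prime $z\nmid d$, quadratic reciprocity gives
$$\Big(\frac{-\varepsilon d}{z}\Big)=\Big(\frac{-1}{z}\Big)\Big(\frac zd\Big).$$
By Dirichlet's theorem, we can choose a prime $z\equiv\varepsilon a\pmod d$ whose residue mod 4 makes this symbol equal to $1$. Then $xz-y^2=\varepsilon d$ has an integer solution $x,y$.

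The lattice with Gram matrix $\left(\begin{smallmatrix}x&y\\y&z\end{smallmatrix}\right)$ is odd and has determinant $\varepsilon d$. Its first dual basis vector has square $\varepsilon z/d\equiv a/d$. That vector therefore generates the discriminant group, and the discriminant form is $(T,\ell)$. Theorem A gives a $\mathbb Z_2$-surface of genus two.

The groups of torus knots and two-bridge knots have two generators. So their Alexander modules are cyclic, and hence so is $T$. ∎
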